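# Exact Two-Point Shortest Path Queries in a Polygonal Domain in $O(n^{4+\varepsilon})$ Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that, for any constant $\varepsilon>0$, a polygonal domain with $n$ vertices and any number of holes can be stored in $O(n^{4+\varepsilon})$ space so that the exact geodesic distance between two arbitrary query points can be found in $O(n^\varepsilon)$ time. The structure is built in $O(n^{4+\varepsilon})$ expected time. Previous structures with this query time use roughly $n^9$ space. The improvement rests on two results. The first removes the visibility constraints at both ends of the path for the price of removing them at one end. The second searches the remaining lower envelope of $m$ four-variate functions in $O(m^{2+\varepsilon})$ space, without constructing it.

## 1 Introduction

Let $P$ be a polygonal domain with $n$ vertices, that is, a polygon that may have holes. The geodesic distance $d(s,t)$ is the length of a shortest path in $P$ from $s$ to $t$. A *two-point query* specifies $s,t\in P$ and asks for $d(s,t)$. Linear space and logarithmic query time suffice if $P$ has no holes [13], or if $s$ is known in advance [16]. The general problem has been far more expensive. Chiang and Mitchell [9] obtained logarithmic query time with $O(n^{11})$ space in 1999. The best bound for polylogarithmic query time is $O(n^{9+\varepsilon})$ space, due to de Berg, Miltzow, and Staals [5].

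This cost affects other problems as well. Van der Laan, Staals, and Theunissen [17] identify it as the obstacle to extending exact dynamic nearest neighbor searching from simple polygons [1] to polygonal domains, and they therefore work with approximate distances. We return to the exact problem. Throughout, we assume that no three vertices of $P$ are collinear.

**Theorem 1.** *Let $P$ be a polygonal domain with $n$ vertices, and let $\varepsilon>0$ be a constant. In $O(n^{4+\varepsilon})$ expected time we can build a data structure of size $O(n^{4+\varepsilon})$ that returns $d(s,t)$ for any $s,t\in P$ in $O(n^\varepsilon)$ worst-case time. A shortest path can then be reported in time proportional to its number of edges.*

Our query time is not polylogarithmic, but allowing more query time was not known to save much space. The trade-off in [5] uses $O(n^{9+\varepsilon}/\ell^{4+O(\varepsilon)})$ space for $O(\ell\log^2 n)$ query time. This is $n^{9-O(\varepsilon)}$ space at our query time, and still about $n^5$ at linear query time.

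The main ingredient of Theorem 1 handles the case in which all candidate paths are unobstructed. A *route* is a function
$$h_j(s,t)=|su_j|+w_j+|v_jt|,$$
where $u_j,v_j\in\mathbb R^2$ and $w_j\in\mathbb R$. We call $v_j$ its *site*. Different routes may share a site.

**Theorem 2.** *Let $\tau$ be a closed triangle, and let $\varepsilon>0$ be a constant. Consider $m$ routes such that*

1. *the sites lie in one open face, outside $\tau$, of the arrangement of the three lines supporting the edges of $\tau$, and*
2. *no line through two distinct sites meets the interior of $\tau$.*

*In $O(m^{2+\varepsilon})$ expected time we can build a data structure of size $O(m^{2+\varepsilon})$ that, given $s\in\mathbb R^2$ and $t\in\tau$, finds a route minimizing $h_j(s,t)$ in $O(m^\varepsilon)$ time.*

For this subproblem, [5] uses a general vertical ray shooting structure [2] of size $O(m^{5+\varepsilon})$.

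**Related Work.** Guo, Maheshwari, and Sack [14] answer two-point queries in $O(h\log n)$ time with $O(n^2)$ space, where $h$ is the number of holes. Bae and Okamoto [4] studied queries with both points on the boundary of $P$. The best space bound for that case is $O(n^{4+\varepsilon})$, with logarithmic query time [5, 22]. If one point is on the boundary, Wang [22] obtains $O(\log^2 n)$ query time with $O(n^5\log n)$ space. For unrestricted points he relates the space to the size of the shortest path map equivalence decomposition, whose known bound does not improve on [5]. Approximate distances need only near-linear space [17, 21].

We take from [5] the idea of applying cuttings to the regions of the shortest path maps of all vertices. Lemma 3 is a form of the Monge property used for planar graphs [11], and Lemma 4 reflects the tree structure of Voronoi diagrams with sites on one face [12]. Conflict lists of random samples are due to Clarkson and Shor [10]. Our two minimax steps follow the arguments behind partition trees [19] and geometric set cover [6]. The new steps are Lemmas 5 and 9 and the recursions built on them.

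## 2 Global Approach

**From shortest paths to links.** Unless $s$ sees $t$, a shortest path between them has a first vertex $u$ and a last vertex $v$, and its length is $|su|+d(u,v)+|vt|$. For each pair $(u,v)$ we describe the possible positions of $s$ by a fan of triangles around $u$, and those of $t$ by a fan around $v$. We call this description a *link*. All links together have $O(n^2)$ triangles. Our goal is a structure whose size is nearly quadratic in this number.

**Removing the visibility constraints.** A cutting with $r^2$ cells reduces the number of unresolved triangles on one side by a factor $r$. Cutting on both sides would cost $r^4$, which is too much. Instead, we divide each fan of a link into blocks and record which pairs of blocks may be used together. If two links use the same sufficiently rich pattern of pairs, then a path of one crosses a path of the other twice, and one of the pairs can be discarded. By the Marcus–Tardos theorem, all but a constant number of links are then left with only linearly many pairs of blocks. Each such pair can be handled by a cutting on one side alone.

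**Searching the lower envelope.** What remains are instances of Theorem 2. We sort the routes by the direction of their sites and divide them into groups. A random sample reduces the candidates for a query to two kinds of sets. Sets of the first kind come from planar cuttings, and their number is nearly quadratic in the reduction they achieve. There are too many sets of the second kind, so we must merge them.

Merging is possible for the following reason. Suppose three groups each contain a pair of routes, and all three first routes are shorter than all three second routes. Then the reverse cannot happen for the same $s$, wherever we move $t$. This comparison therefore depends on $s$ alone, and we can treat it with planar tools. The pigeonhole principle supplies such triples for all but a constant number of groups.

**Conventions and tools.** We use the real RAM, in which roots of polynomials of constant degree can be computed in constant time. We assume $\varepsilon\le 1$. A set is *simple* if it is semialgebraic and its description complexity is bounded by an absolute constant. A set *crosses* a cell if it meets the cell but does not contain it. A line crosses a triangle if it meets its interior. We use three known results, in which all hidden constants are absolute.

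- **Cuttings** [3, 7, 8]. For a finite weighted family of simple sets in the plane and $r\ge1$, the plane can be partitioned into $O(r^2)$ simple cells, each crossed by sets of at most a $1/r$ fraction of the total weight. For a family of lines, the cells can be taken to be possibly unbounded triangles. This partition is a *$(1/r)$-cutting*.
- **Sampling** [15, 23]. Ranges defined by a fixed first-order formula over the reals have bounded VC-dimension. For such ranges, any probability distribution on a finite ground set has a *$(1/r)$-net* of size $O(r\log r)$, which meets every range of probability at least $1/r$. It also has a *$(1/r)$-approximation*: a multiset of prescribed size $O(r^2\log r)$ in which the frequency of every range is within $1/r$ of its probability.
- **Marcus–Tardos theorem** [18]. For every permutation matrix $\Pi$ there is a constant $c_\Pi$ such that any $k\times k$ zero-one matrix with more than $c_\Pi k$ ones has a submatrix with ones wherever $\Pi$ has ones.

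For constant $r$, cuttings and nets can be computed in expected linear time.

**Organization.** Section 3 proves Theorem 2. Section 4 deals with visibility and proves Theorem 1.

## 3 Searching among unobstructed routes

Throughout this section, $\tau$ and the routes are as in Theorem 2.

### 3.1 Moving the target point

**Lemma 3.** *The routes can be ordered so that, for all $z,z'\in\tau$, the sequence $D_j=|v_jz|-|v_jz'|$ is first nondecreasing and then nonincreasing, or the other way round. If $z\ne z'$, then no three distinct sites have the same value $D_j$. If moreover $z$ and $z'$ lie on a common edge of $\tau$, then no two distinct sites do.*

*Proof.* All sites lie strictly beyond the line supporting some edge of $\tau$. Seen from any $y\in\tau$, their directions therefore lie in an open half-circle. A line through two distinct sites meets $\tau$ at most in a corner. So the counterclockwise order of the sites is strict, and is the same from every $y\in\tau$ other than a corner. We order the routes accordingly.

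Let $z\neq z'$, and move $y$ from $z'$ to $z$ at unit speed. The distance $|v_jy|$ changes at rate $-\cos\alpha_j(y)$, where $\alpha_j(y)$ is the counterclockwise angle from the direction of motion to the direction of $v_j$. The line through $z$ and $z'$ splits the ordered sites into a prefix and a suffix; a site on the line may join either part. The rate strictly increases along the part to the left of the line, and strictly decreases along the part to the right. By integration, the same holds for $D_j$. If $z$ and $z'$ lie on a common edge, one of the two parts is empty. ∎

Fix $s$ and a nonempty set $R$ of routes, and let $E(z)=\min_{i\in R}h_i(s,z)$. A site is *nearest* at $z$ if it belongs to a route of $R$ that attains $E(z)$. A route $j$ *undercuts* $z$ if $h_j(s,z)<E(z)$. A point of $\tau$ is a *junction* if it is a corner, or lies on an edge and has at least two nearest sites, or has at least three nearest sites.

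**Lemma 4.** *For every $t\in\tau$ there are junctions $p_1,p_2$ such that every route that undercuts $t$ also undercuts $p_1$ or $p_2$.*

*Proof.* Let $i\in R$ attain $E(t)$. Move a point $z$ from $t$ directly away from $v_i$ until it is on the boundary of $\tau$ or has a second nearest site. During this motion $E=h_i$ grows at unit rate, and no route grows faster. So every route that undercuts $t$ undercuts $z$. If $z$ is a junction, we are done.

Otherwise there are two cases. If $z$ is on an edge, it has one nearest site, and we let $\Gamma$ be that edge. If $z$ is in the interior, it has exactly two nearest sites $v_i$ and $v_{i'}$, and we let $\Gamma$ be the curve $h_i=h_{i'}$. This curve is a line or a hyperbola branch, since $z$ is not collinear with the two sites.

Follow $\Gamma$ from $z$ in both directions to the first junctions $p_1$ and $p_2$. Between them we have $E=h_i$. Let $j$ undercut $z$. If $v_j$ is nearest at $z$, then $h_j-h_i$ is constant on this arc. Otherwise $h_j-h_i$ has at most one zero on the arc, because two zeros would contradict Lemma 3. In both cases it is negative at $p_1$ or at $p_2$. ∎

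Every junction has a *label* $\omega$ of one of three forms: one route of $R$ and a corner; two routes with distinct sites and an edge; or three routes with distinct sites. There are $O(|R|^3)$ labels. For any $s$, Lemma 3 shows that there is at most one point $p_\omega(s)\in\tau$ that lies on the specified corner or edge, if there is one, and at which the specified routes are equal. Let $\theta_\omega(s)$ be their common value there.

We call $\omega$ *active* at $s$ if $p_\omega(s)$ exists and no route of $R$ is below $\theta_\omega(s)$ at that point. For a route $j$, define the simple set
$$Z_{\omega,j}=\{s : p_\omega(s)\text{ exists and } h_j(s,p_\omega(s))<\theta_\omega(s)\}.$$

### 3.2 A covering lemma

For real $g,\nu>0$, a *$(g,\nu)$-state* is a set $S$ of routes divided into at most $g$ *groups* of at most $\nu$ routes each. The groups must lie in disjoint intervals of the order from Lemma 3. A *probe* is a triple $X=(s_X,z_X,\theta_X)\in\mathbb R^2\times\tau\times\mathbb R$. Its *low set* is
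$$L_X=\{j\in S:h_j(s_X,z_X)<\theta_X\}.$$

The next lemma covers most of each low set by one of about $\lambda^2$ sets, each a factor of about $\lambda$ smaller than the state. It is essential that neither $\mu$ nor the number of sets depends on the number of probes.

**Lemma 5.** *For every integer $\lambda\ge4$ there is an integer $\mu\ge\lambda$ with the following property. Let $S$ be a $(g,\nu)$-state and let $\mathcal X$ be a set of $N$ probes. Call a group* heavy *for $X$ if it contains more than $\nu/\mu$ routes of $L_X$. Then there are*

- *at most $2\cdot3^N$* exceptional *groups, and*
- *$O(\lambda^2\log\lambda)$ subsets of $S$, each of size at most $3g\nu/\lambda$,*

*such that for every $X\in\mathcal X$ one of the subsets contains every route of $L_X$ whose group is neither exceptional nor heavy for $X$. The hidden constant is absolute. For constant $N$ and $\lambda$, the groups and subsets can be found in $O(g\nu)$ time.*

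*Proof.* For a route $j$, let $P_j$ be the set of probes $X$ such that $j\in L_X$ and the group of $j$ is not heavy for $X$. The *type* of an ordered pair $(j,j')$ of routes from one group is $(P_j\setminus P_{j'},\,P_{j'}\setminus P_j)$. There are at most $3^N$ types. A group is exceptional if it contains a pair whose type occurs in at most two groups. This gives at most $2\cdot 3^N$ exceptional groups.

*Step 1: separators.* Consider a type $(\mathcal Y,\mathcal Y')$ that occurs in three different groups, for pairs $(j_e,j'_e)$ with $e=1,2,3$. Its *separator* is the simple set
$$Z=\{s:\ \exists z\in\tau\ \exists\theta\in\mathbb R\ \text{ with }\ h_{j_e}(s,z)<\theta\le h_{j'_e}(s,z)\text{ for }e=1,2,3\}.$$
We claim that $s_X\in Z$ for all $X\in\mathcal Y$, and $s_X\notin Z$ for all $X\in\mathcal Y'$.

If $X\in\mathcal Y$, none of the three groups is heavy for $X$. Hence $j_e\in L_X$ and $j'_e\notin L_X$ for each $e$, and so $s_X\in Z$.

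If $X\in\mathcal Y'$, then in the same way
$$h_{j'_e}(s_X,z_X)<\theta_X\le h_{j_e}(s_X,z_X)\qquad(e=1,2,3).$$
Suppose that $s_X\in Z$, with witnesses $z$ and $\theta$. Then $D_j=|v_jz|-|v_jz_X|$ satisfies $D_{j_e}<\theta-\theta_X<D_{j'_e}$ for each $e$. The three groups lie in disjoint intervals, so $D_j-(\theta-\theta_X)$ changes sign at least three times. This contradicts Lemma 3 and proves the claim.

For a cell $\Delta$, let $S(\Delta)$ be the set of routes $j$ in non-exceptional groups for which some $X\in P_j$ has $s_X\in\Delta$. Call $\Delta$ *good* if $|S(\Delta)|\le3g\nu/\lambda$. It suffices to cover the points $s_X$ by $O(\lambda^2\log\lambda)$ good cells.

*Step 2: cells that no separator crosses often.* Let $c_0$ be such that a $(1/\lambda)$-cutting for separators has at most $c_0\lambda^2$ cells. Fix any probability distribution on $\mathcal X$. Call a simple cell *large* if it contains $s_X$ with probability at least $1/(c_0\lambda^2)$.

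For any probability distribution on the separators, a $(1/\lambda)$-cutting has a large cell, and a random separator crosses this cell with probability at most $1/\lambda$. There are finitely many separators, so the minimax theorem applies. It yields a distribution on large cells such that every separator crosses the random cell with probability at most $1/\lambda$.

Crossing is a first-order relation between simple sets. We may therefore take a $(1/\lambda)$-approximation $\Delta_1,\dots,\Delta_k$ of this distribution, where $k=O(\lambda^2\log\lambda)$ depends only on $\lambda$. Every separator crosses $\Delta_a$ for at most $2k/\lambda$ indices $a$. We now set
$$\mu=2^{k+1}k\lambda .$$

*Step 3: one of these cells is good.* The *trace* of a route $j$ is the set $\{a: j\in S(\Delta_a)\}$. Call a trace *big* if it has more than $2k/\lambda$ elements. Fix a non-exceptional group and a big trace $T$, and let $F$ be the set of routes in this group with trace $T$. We claim that $|F|\le2k\nu/\mu$.

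For each $j\in F$ and $a\in T$, choose a probe $X(j,a)\in P_j$ with $s_{X(j,a)}\in\Delta_a$. Draw an arc from $j$ to $j'\in F$ if $j'\in L_{X(j,a)}$ for some $a\in T$. The group is not heavy for any of these probes, so each route has at most $k\nu/\mu$ outgoing arcs, including its loop.

If $|F|>2k\nu/\mu$, there are distinct $j,j'\in F$ with no arc in either direction. For every $a\in T$ we then have $X(j,a)\in P_j\setminus P_{j'}$ and $X(j',a)\in P_{j'}\setminus P_j$. The group is not exceptional, so the type of $(j,j')$ has a separator. By Step 1, this separator crosses $\Delta_a$ for every $a\in T$, which contradicts Step 2. The claim follows.

There are at most $2^k$ traces, so each group has at most $2^{k+1}k\nu/\mu=\nu/\lambda$ routes with a big trace. Therefore
$$\sum_{a=1}^k|S(\Delta_a)|\ \le\ g\nu\cdot\frac{2k}{\lambda}+\frac{g\nu}{\lambda}\cdot k\ =\ k\cdot\frac{3g\nu}{\lambda},$$
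and some $\Delta_a$ is good.

*Step 4: the cover.* We have shown that every distribution on $\mathcal X$ has a good cell that contains $s_X$ with probability at least $1/(c_0\lambda^2)$. By the minimax theorem, there is a distribution on good cells such that every point $s_X$ lies in the random cell with at least this probability. A $1/(c_0\lambda^2)$-net of this distribution consists of $O(\lambda^2\log\lambda)$ good cells that cover all points $s_X$.

Finally, let $N$ and $\lambda$ be constant. The sets $P_j$ and the exceptional groups can be computed in $O(g\nu)$ time. The set $S(\Delta)$ depends only on which points $s_X$ lie in $\Delta$. So we can find the subsets by trying all partitions of $\mathcal X$. ∎

### 3.3 The data structure

**Parameters.** Let $\gamma=\varepsilon/6$, $b=\lceil28/\varepsilon\rceil$, $C=3b+1$, and $\delta=\varepsilon/C$. Let $\lambda$ be a sufficiently large constant; note that $\gamma$, $b$, $C$, and $\delta$ do not depend on it. Take $\mu$ from Lemma 5, and let $K=\mu^b$. The *potential* of a $(g,\nu)$-state is
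$$\Phi=g^C\nu^{2+\varepsilon}.$$
A nonempty state has $g,\nu\ge1$, and hence $\Phi\ge g\nu\geq 1$.

We will often *split* a subset of a state that has size at most $g\nu/\kappa$, for some $\kappa>1$. At most $g/\kappa^\gamma$ groups contain more than $\nu/\kappa^{1-\gamma}$ routes of the subset. So the subset is the union of a $(g/\kappa^\gamma,\nu)$-state and a $(g,\nu/\kappa^{1-\gamma})$-state. Since $\gamma C\ge3$ and $(1-\gamma)(2+\varepsilon)\ge2+\varepsilon/2$, their total potential is at most
$$2\kappa^{-2-\varepsilon/2}\,\Phi. \tag{1}$$

**The tree of states.** We divide the $m$ ordered routes into $\lceil m^\delta\rceil$ consecutive *original groups* of nearly equal size. They form the state at the root of a tree. Every group in the tree will be a subset of an original group. A node with a nonempty $(g,\nu)$-state $S$ is processed as follows.

First, compute a $(1/\mu^2)$-net $R\subseteq S$ for the low sets of all possible probes. It has size $O(\mu^2\log\mu)$, so there are $O(\mu^7)$ labels. For every label $\omega$, compute a $(1/K)$-cutting for the sets $Z_{\omega,j}$ with $j\in S$.

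Next, consider every pair $(\omega,\Delta)$ in which $\Delta$ is a cell of the cutting of $\omega$, and $\omega$ is active at some point of $\Delta$. Choose such a point $s_X$, and form the probe
$$X=(s_X,\,p_\omega(s_X),\,\theta_\omega(s_X)).$$
The number of probes is $N=O(\mu^7K^2)=O(K^{2+\varepsilon/4})$. Since $\omega$ is active at $s_X$, the low set $L_X$ misses $R$. Hence $|L_X|\le g\nu/\mu^2$, and at most $g/\mu$ groups are heavy for $X$.

Apply Lemma 5 to these probes, and create three kinds of children.

- **(a)** For each pair $(\omega,\Delta)$, take the routes $j$ for which $Z_{\omega,j}$ crosses $\Delta$, and split them with $\kappa=K$.
- **(b)** For each probe, take its heavy groups. They form a $(g/\mu,\nu)$-state.
- **(c)** Split each subset given by Lemma 5 with $\kappa=\lambda/3$.

The node stores $R$, the cuttings, the names of the exceptional groups, and pointers to its nonempty children. This takes constant space.

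**Lemma 6.** *For sufficiently large $\lambda$, the tree has size $O(m^{2+2\varepsilon})$ and can be built in that much expected time. Given $(s,t)$, in $O(m^{\varepsilon\delta/2})$ time we can list routes and original groups such that a listed route, or a route in a listed group, minimizes $h_j(s,t)$.*

*Proof.* By (1), the total potential of the children of a node, divided by the potential of the node, is at most
$$O(K^{2+\varepsilon/4})\cdot 2K^{-2-\varepsilon/2}\;+\;O(K^3)\cdot\mu^{-C}\;+\;O(\lambda^2\log\lambda)\cdot2(\lambda/3)^{-2-\varepsilon/2}.$$
The hidden constants are absolute, and $K^3\mu^{-C}=1/\mu$. All three terms thus tend to zero as $\lambda$ grows. Choose $\lambda$ so that their sum is at most $1/2$. Processing a node takes $O(g\nu)=O(\Phi)$ expected time. The size and construction time are therefore proportional to the potential of the root, which is $O(m^{\delta C}m^{2+\varepsilon})=O(m^{2+2\varepsilon})$.

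When a query reaches a node, we list the routes of $R$ and the original groups that contain its exceptional groups. In constant time we find the junctions $p_1,p_2$ of Lemma 4 and a label for each of them that is active at $s$. For each of the two labels $\omega$, we find the cell $\Delta$ that contains $s$. The pair $(\omega,\Delta)$ has a probe $X$. We continue in the children of kind (a) for $(\omega,\Delta)$, the child of kind (b) for $X$, and the children of kind (c) for the subset that Lemma 5 provides for $X$.

To see that this is correct, let $j$ be optimal in the state of the node. If $j$ does not undercut $t$, then a route of $R$ is optimal too. Otherwise, Lemma 4 gives $s\in Z_{\omega,j}$ for one of the two labels. If $Z_{\omega,j}$ crosses $\Delta$, then $j$ is in a visited child of kind (a). If not, then $\Delta\subseteq Z_{\omega,j}$, and so $j\in L_X$. In that case the group of $j$ is exceptional, or $j$ is in a visited child of kind (b) or (c). Correctness follows by induction.

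A query visits at most ten children of any node. In every child the product $g\nu$ is smaller by a factor of at least $(\lambda/3)^\gamma$. The query thus visits $O(m^\eta)$ nodes, where $\eta=\log10/(\gamma\log(\lambda/3))$. For large $\lambda$ we have $\eta\le\varepsilon\delta/2$. ∎

*Proof of Theorem 2.* We store the tree of Lemma 6, and we build the whole structure recursively on each original group. Sets of constant size are searched directly. A query evaluates the listed routes and recurses in the listed groups. The space $S(m)$ and query time $Q(m)$ satisfy
$$S(m)\le O(m^{2+2\varepsilon})+\lceil m^\delta\rceil\, S(\lceil m^{1-\delta}\rceil),\qquad Q(m)\le O(m^{\varepsilon\delta/2})\bigl(1+Q(\lceil m^{1-\delta}\rceil)\bigr).$$
Hence $S(m)=O(m^{2+2\varepsilon})$ and $Q(m)=O(m^\varepsilon)$. The expected construction time satisfies the same recurrence as the space. Replacing $\varepsilon$ by $\varepsilon/2$ completes the proof. ∎

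## 4 Handling visibility

We assume that the query points lie in the interior of $P$ and avoid the finitely many lines and conics that occur in the construction. A symbolic perturbation of the query enforces this with constant overhead. Our answer has the form $|st|$ or $|su|+d(u,v)+|vt|$. These expressions and $d$ are continuous, so the answer is also correct for the unperturbed points.

### 4.1 Describing shortest paths by links

A *fan* at a vertex $u$ is a nonempty counterclockwise list of triangles in $P$, each with $u$ as a corner. Their cones at $u$ must have disjoint interiors and lie in one axis-parallel quadrant. The *cone* of a fan is the smallest convex cone with apex $u$ that contains it.

A *link* $(u,v,A,B)$ consists of a fan $A$ at $u$ and a fan $B$ at $v$. Its *weight* is $|A|+|B|$. The link *admits* a query $(s,t)$ if $s$ is interior to a triangle of $A$ and $t$ is interior to a triangle of $B$. In that case $|su|+d(u,v)+|vt|$ is the length of a path in $P$. The link *serves* the query if it admits it and this length equals $d(s,t)$.

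A set of links is *proper* if, for any two of its links with the same $u$ and $v$, the cones of their first fans or the cones of their second fans have disjoint interiors. A *search structure* for a set of links returns either nothing or a pair $(u,v)$ such that $s$ sees $u$ and $t$ sees $v$. If some link in the set serves the query, it must return a pair with $|su|+d(u,v)+|vt|=d(s,t)$.

**Lemma 7.** *In $O(n^2\log n)$ time we can compute a proper set of links of total weight $O(n^2)$ that serves every query in which $s$ does not see $t$.*

*Proof.* For each vertex $u$, compute its shortest path map in $O(n\log n)$ time [16]. This map has size $O(n)$. It divides $P$ into regions according to the last vertex $v$ on a shortest path from $u$, and each region is star-shaped from its vertex $v$. Joining $v$ to the corners of its region yields $O(n)$ sectors in total. The far side of a sector is a segment or a hyperbolic arc. In the latter case, the foci of the arc are the vertices of the two adjacent regions.

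We replace the curved sectors by triangles in $P$. Consider an arc with endpoints $p_1,p_2$, inner focus $v$, and outer focus $v'$. After a constant number of subdivisions, we may assume that it subtends an angle less than $\pi$ at $v$. The sector of $v$ is then convex, so it contains the region between the arc and its chord. The triangle $v'p_1p_2$ is the union of that region and the sector of $v'$. It therefore lies in $P$, and we use it for $v'$.

Let the tangents at $p_1$ and $p_2$ meet in $z$. Every tangent of a hyperbola separates the foci. It follows that $z$ lies in the triangle $v'p_1p_2$ and that the quadrilateral $vp_1zp_2$ is convex. This quadrilateral contains the sector of $v$ and lies in $P$. We use the triangles $vp_1z$ and $vzp_2$ for $v$.

Let $B_{uv}$ be the list of triangles obtained for $v$ in the map of $u$. For each pair $(u,v)$, cut the lists $B_{vu}$ and $B_{uv}$ into quadrants, and form the at most 16 resulting links. This set of links is proper and has weight $O(n^2)$.

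Suppose a shortest path from $s$ to $t$ has first vertex $u$ and last vertex $v$. Its subpaths are shortest paths, and the query points avoid all bisectors. So $s$ is in the region of $u$ in the map of $v$, and $t$ is in the region of $v$ in the map of $u$. One of the links for $(u,v)$ thus serves the query. ∎

**Lemma 8.** *A set of $m$ links, each with one triangle in each fan, has a search structure with $O(m^{2+\varepsilon})$ size and expected construction time, and $O(m^\varepsilon)$ query time.*

*Proof.* First suppose that a triangle $\tau$ is contained in the second triangle of every link, and that we only get queries admitted by all links, with $t\in\tau$. Each link defines a route with $w_j=d(u_j,v_j)$.

At most six vertices lie on the lines supporting the edges of $\tau$. For each of them, the routes with that site are handled by an additively weighted Voronoi diagram in the variable $s$. We divide the other routes into classes according to the face of the arrangement of these lines that contains their site. No site lies in the interior of $\tau$, so each class satisfies the first condition of Theorem 2.

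Suppose a line through two distinct sites of a class met the interior of $\tau$ in a point $z$. Both sites are beyond a common edge line, so one of them, say $v'$, lies between $z$ and the other site $v$. Then $v'$ is interior to a triangle with corner $v$ that is contained in $P$. This is impossible for a vertex of $P$. So Theorem 2 applies to each class.

We remove the two suppositions by the usual two-level cutting tree. For a large constant $r$, take a $(1/r)$-cutting for the $3m$ lines supporting the second triangles. For each cell $\tau$, store the links whose second triangle contains $\tau$ in the structure above. Recurse on the at most $3m/r$ links that have a line crossing $\tau$. This gives
$$S(m)\le O(m^{2+\varepsilon})+O(r^2)\,S(3m/r),\qquad Q(m)\le O(m^\varepsilon)+Q(3m/r).$$
For large $r$, the solutions are $O(m^{2+\varepsilon})$ and $O(m^\varepsilon)$. Repeating this step for the first triangles, with the structure just obtained as the secondary structure, gives the same recurrences. ∎

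### 4.2 Discarding pairs of blocks

Let $\mathcal H$ be a proper set of links of total weight at most $M$. Let $\lambda$ and $\Lambda$ be large constants with $\lambda\ll\Lambda$, unrelated to those of Section 3. A link of weight $w$ is *wide* if $w\ge\lambda$.

We divide each fan of a wide link into at most $\lambda$ consecutive *blocks* of at most $\lceil w/\lambda\rceil\le2w/\lambda$ triangles. Choosing block $i$ of the first fan and block $j$ of the second gives the *sublink* $(i,j)$, of weight at most $4w/\lambda$. The lines bounding the cones of the blocks are the *first lines* and *second lines* of the link. We give each of them weight $w$. The first lines of all wide links have total weight at most $2\lambda M$, and so do the second lines.

Compute $(1/\Lambda)$-cuttings $\Xi_1$ and $\Xi_2$ for the first and second lines, respectively. A pair of cells $(\sigma,\tau)\in\Xi_1\times\Xi_2$ is *feasible* for a wide link if

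- none of its first lines crosses $\sigma$,
- none of its second lines crosses $\tau$, and
- it admits a query in the interior of $\sigma\times\tau$.

Then $\sigma$ lies in the cone of one block of the first fan, and $\tau$ lies in the cone of one block of the second fan.

A *grid* of a link is an array $(\sigma_{xy},\tau_{xy})_{1\le x,y\le8}$ of feasible pairs with two properties. If $x<x'$, then $\sigma_{xy}$ lies in the cone of an earlier block than $\sigma_{x'y'}$, for all $y,y'$. If $y<y'$, then $\tau_{xy}$ lies in the cone of an earlier block than $\tau_{x'y'}$, for all $x,x'$.

**Lemma 9.** *Suppose the same array is a grid of two distinct links of $\mathcal H$. Then in constant time we can find one of the two links and a pair of the array such that this link serves no query in the interior of this pair.*

*Proof.* Let the links be $\ell=(u,v,A,B)$ and $\ell'=(u',v',A',B')$. They share a feasible pair and $\mathcal H$ is proper, so $u\ne u'$ or $v\ne v'$. Define
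$$\phi(p)=|pu|-|pu'|,\qquad \psi(q)=|qv|-|qv'|+d(u,v)-d(u',v').$$
Going from $p$ to $q$ by way of $u$ and $v$ is longer than going by way of $u'$ and $v'$ by exactly $\phi(p)+\psi(q)$.

Suppose first that $u\ne u'$. Call an ordered pair of indices $(x,x')$ *crossing* if, for all $y$ and $y'$, every segment from $u$ to the interior of $\sigma_{xy}$ properly crosses every segment from $u'$ to the interior of $\sigma_{x'y'}$. Its *value set* consists of the values of $\phi$ at all these crossing points. We show that there are two crossing pairs whose value sets satisfy $I^-\le I^+$, meaning that no element of $I^-$ exceeds an element of $I^+$.

Seen from $u$, the eight rows of cells $\sigma_{xy}$ occupy interior-disjoint cones in one quadrant. The line $uu'$ enters at most one of these cones. So four rows $x_1<x_2<x_3<x_4$ lie on the same side of it. Rotate the plane so that the line is horizontal and these rows are above it. Let $u_L$ be the left one of $u,u'$, and $u_R$ the right one. For a point $p$ above the line, let $\alpha_L(p),\alpha_R(p)\in(0,\pi)$ be its polar angles around $u_L$ and $u_R$. Since the array is a grid of both links, both angles increase from each of the four rows to the next.

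If $\alpha_L(p)<\alpha_L(p')$ and $\alpha_R(p)<\alpha_R(p')$, then the segments $u_Lp$ and $u_Rp'$ cross properly, because the line through either one separates the endpoints of the other. So we obtain one crossing pair by assigning row $x_1$ to $u_L$ and row $x_2$ to $u_R$. We obtain another by assigning $x_3$ to $u_L$ and $x_4$ to $u_R$. At every crossing point of the second pair, both angles are larger than at every crossing point of the first. By the law of sines,
$$|pu_L|-|pu_R|=|u_Lu_R|\cdot\frac{1-\tan(\alpha_L/2)\tan(\alpha_R/2)}{1+\tan(\alpha_L/2)\tan(\alpha_R/2)},$$
which decreases in both angles. The two value sets are therefore ordered, as claimed.

If $u=u'$, all the segments meet in $u$. We then take any two pairs of indices, with meeting point $u$ and value sets $I^-=I^+=\{0\}$.

The same argument for $v$, $v'$, $\psi$, and the columns of cells $\tau_{xy}$ gives two pairs of column indices with value sets $J^-\le J^+$. Since $I^-+J^-\le I^++J^+$, either all elements of $I^++J^+$ are nonnegative or all elements of $I^-+J^-$ are nonpositive.

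In the first case, let $(x,x')$ and $(y,y')$ be the pairs that give $I^+$ and $J^+$. We claim that $\ell$ serves no query $(s,t)$ in the interior of $\sigma_{xy}\times\tau_{xy}$. Suppose $\ell$ admits such a query. By feasibility, $\ell'$ admits a query $(s',t')$ in the interior of $\sigma_{x'y'}\times\tau_{x'y'}$. The segments $su$ and $s'u'$ meet in a point $p$, the segments $vt$ and $v't'$ meet in a point $q$, and $\phi(p)+\psi(q)\ge0$.

Consider the path that goes from $s$ to $p$, then to $u'$, along a shortest path to $v'$, then to $q$, and finally to $t$. It lies in $P$ and has length at most $|su|+d(u,v)+|vt|$. At least one of $p$ and $q$ is a proper crossing. There the path has a corner in the interior of $P$, so it can be shortened. Hence $\ell$ does not serve $(s,t)$.

In the second case, the symmetric argument shows that $\ell'$ serves no query in the interior of $\sigma_{x'y'}\times\tau_{x'y'}$, where we now use the pairs that give $I^-$ and $J^-$. Deciding which case holds involves only a constant number of simple sets. ∎

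**Lemma 10.** *There is an absolute constant $c$ with the following property. In $O(M)$ time we can mark $O(1)$ wide links as* special*, and select some sublinks of every other wide link and assign each selected sublink $(i,j)$ to one of its two blocks, so that:*

1. *each block is assigned at most $c$ sublinks, and*
2. *if a non-special wide link serves a query in the interior of one of its feasible pairs, then one of its selected sublinks serves that query.*

*Proof.* Initially, all feasible pairs of all wide links are *live*. While two links have a common grid of live pairs, apply Lemma 9 and kill the pair it returns, for the link it returns. There are only constantly many possible arrays, and each link has constantly many pairs. So this process takes $O(M)$ time with a table indexed by arrays. Afterwards, each array is a grid of live pairs for at most one link. The links that still have such a grid are special, and there are $O(1)$ of them.

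For every other wide link, select the sublink $(i,j)$ if some live pair lies in the cones of blocks $i$ and $j$. A killed pair contains no query that the link serves, which proves the second property.

View the selected sublinks of a link as the ones of a zero-one matrix. Let $\Pi$ be the $64\times64$ permutation matrix with ones in positions $(8(x-1)+y,\ 8(y-1)+x)$, for $1\le x,y\le8$. An occurrence of $\Pi$ would give a grid of live pairs, so there is none. By the Marcus–Tardos theorem, every $k\times k'$ submatrix has at most $c\max(k,k')$ ones, where $c=c_\Pi$. It therefore has a row or a column with at most $c$ ones. Repeatedly remove such a row or column, and assign its remaining ones to the corresponding block. This proves the first property. ∎

### 4.3 The final data structure

We now build a search structure for a proper set $\mathcal H$ of weight at most $M$. We apply Lemma 10 and store the special links explicitly. Every link that is not wide is replaced by all combinations of one triangle from each of its fans. This gives at most $\lambda M$ links, which we store using Lemma 8.

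In addition to $\Xi_1$ and $\Xi_2$, we compute coarser $(1/\lambda)$-cuttings $\Xi'_1$ and $\Xi'_2$ for the first and second lines. We recurse on the following sets.

- For each $\sigma\in\Xi_1$: the wide links that have a first line crossing $\sigma$.
- For each $\sigma\in\Xi'_1$: the selected sublinks that are assigned to a block of a first fan whose cone meets the interior of $\sigma$.
- The corresponding sets for the cells of $\Xi_2$ and $\Xi'_2$, using second lines and second fans.

All these sets are proper, because the cones of different blocks of a fan have disjoint interiors.

**Space and construction time.** A set for a cell of $\Xi_1$ or $\Xi_2$ has weight at most $2\lambda M/\Lambda$.

Now consider a cell $\sigma\in\Xi'_1$. Suppose a link $\ell$ has weight $w_\ell$, and $k_\ell$ of its first lines cross $\sigma$. Then the cones of at most $1+k_\ell$ blocks of its first fan meet the interior of $\sigma$. The cutting guarantees that $\sum_\ell k_\ell w_\ell\le2M$. By Lemma 10, the set for $\sigma$ has weight at most
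$$\sum_\ell(1+k_\ell)\cdot c\cdot\frac{4w_\ell}{\lambda}\ \le\ \frac{12cM}{\lambda}.$$
The same holds for $\Xi'_2$. For an absolute constant $c_1$, the space and the expected construction time therefore satisfy
$$S(M)\le O(M^{2+\varepsilon})+c_1\Lambda^2\,S(2\lambda M/\Lambda)+c_1\lambda^2\,S(12cM/\lambda).$$
Choose first $\lambda$ and then $\Lambda$ so large that
$$c_1\lambda^2(12c/\lambda)^{2+\varepsilon}\le\tfrac14\qquad\text{and}\qquad c_1\Lambda^2(2\lambda/\Lambda)^{2+\varepsilon}\le\tfrac14.$$
Then $S(M)=O(M^{2+\varepsilon})$.

**Answering a query.** We test each special link by binary search in its two fans, and we query the structure of Lemma 8. We then locate $s$ in $\Xi_1$ and $\Xi'_1$, locate $t$ in $\Xi_2$ and $\Xi'_2$, and recurse in the four corresponding sets. We return the best pair found. Every pair considered gives a path in $P$.

Suppose that a link $\ell\in\mathcal H$ serves the query. If $\ell$ is special or not wide, we find an optimal pair directly. Otherwise, let $\sigma\in\Xi_1$ contain $s$ and let $\tau\in\Xi_2$ contain $t$. If a first line of $\ell$ crosses $\sigma$, or a second line crosses $\tau$, then $\ell$ is in one of the four sets. If not, $(\sigma,\tau)$ is feasible for $\ell$, and by Lemma 10 a selected sublink serves the query. This sublink is assigned either to its first block, whose cone contains $s$, or to its second block, whose cone contains $t$. In both cases it is in one of the four sets. Correctness follows by induction.

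The query time satisfies $Q(M)\le O(M^\varepsilon)+4Q(M/\kappa)$, where $\kappa=\min\{\lambda/(12c),\,\Lambda/(2\lambda)\}$. We may choose the constants so that $\kappa^\varepsilon\ge8$. Then $Q(M)=O(M^\varepsilon)$.

*Proof of Theorem 1.* We first test whether $s$ sees $t$. As in [5], this takes $O(\log n)$ time with the visibility complex [20], which has size $O(n^2)$. If $s$ sees $t$, the answer is $|st|$. Otherwise we query the search structure for the links of Lemma 7, for which $M=O(n^2)$. With $\varepsilon/2$ in place of $\varepsilon$, this gives the stated bounds. The structure returns vertices $u$ and $v$. A shortest path consists of the segment $su$, the path from $u$ to $v$ in the stored shortest path tree of $u$, and the segment $vt$. ∎

**Remark.** The hidden constants grow very quickly as $\varepsilon$ decreases. In particular, $\mu$ in Lemma 5 is exponential in a power of $\lambda$, so we cannot take $\lambda$ polynomial in $n$ to obtain a recursion of constant depth. We leave open whether the same space bound permits polylogarithmic query time. We also do not prove that the exponent four is optimal; the lower bound in [5] is quadratic and conditional.
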